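\documentclass[aps,prb,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{Optimal bounds on the velocity and position auto correlation functions\\ of a Brownian particle in an anharmonic well}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Brownian particle obeying a linear force-velocity relation is a minimal model of a molecular motor, and its correlation functions are known exactly in a harmonic well. We study the same inertial dynamics in a general well, in any dimension. If the curvature of the well is everywhere at least $k>0$, we prove that the harmonic results become upper bounds at all times. Below critical damping, the harmonic envelopes bound the velocity and position auto correlation functions. At and above critical damping, the harmonic position correlation is itself an upper bound. More generally, every normalized steady state correlation function is bounded by $(1+2\lambda_*t)e^{-\lambda_*t}$. The rate $\lambda_*$ follows from a cubic equation involving the friction, the least curvature and the Poincar\'e constant $\rho$ of the well. It is the best possible dimension independent rate for all values of these parameters, including negative curvature. For convex wells, its maximum over the friction is $(2-\sqrt2)\sqrt\rho$, nearly seven times the best earlier explicit rate known to us.
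\end{abstract}
\maketitle

\section{\textbf{Introduction}}

The position and velocity auto correlation functions measure how fast a trapped Brownian particle forgets its initial state. In a harmonic well, Langevin's equation is linear and both functions are classical~\cite{uo,risken}. Real traps are anharmonic. The equations for the moments then do not close, and the evolution operator is not self-adjoint. Even the decay rate is usually obtained only numerically or in limiting cases~\cite{risken}.

The same problem arises for molecular motors, which slow down under a load and are often modelled by a linear force-velocity relation~\cite{howard,ganguly}. Arsha, Shabina and Sahoo~\cite{source} studied an inertial particle subject to the force $f_s(1-v/v_0)$. In a harmonic well they found damped oscillations of the correlation functions, with a non-systematic dependence on the viscous coefficient. Their calculation relies on the linearity of the restoring force.

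For general wells, exponential decay follows from the theory of hypocoercivity~\cite{villani,dms}. Cao, Lu and Wang~\cite{clw} showed that a convex well with Poincar\'e constant $\rho$ relaxes at a rate of order $\sqrt\rho$ for a suitable friction; see also Ref.~[\onlinecite{el}]. The best explicit rate that we know of is due to Fan, Li and Lu~\cite{fll}, and is about $0.085\sqrt\rho$. Estimates of the same order hold for the relative entropy~\cite{lu}. For a particle of mass $m$ in a well of curvature at least $k$, at critical damping, Borkowski and N\"usken~\cite{bn} bounded the relative entropy of the position by a multiple of $e^{-t\sqrt{k/m}}$. Since the entropy is quadratic in small deviations, this corresponds to half the harmonic rate. These results fix the scaling of the rate, but not its value. The sharp rate of relaxation from a given initial state in such wells was recently listed as an open problem~\cite{bourabee}.

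In this work, we determine the optimal rate for every friction. We obtain a variational principle for the decay rate in an arbitrary well [Eq.~(\ref{var})] and an explicit bound on all correlation functions [Eq.~(\ref{main})], whose rate cannot be improved [Eq.~(\ref{opt})]. We also show that the harmonic formulas give bounds for every stiffer well, with the exact prefactors [Eqs.~(\ref{under}) and (\ref{overx})].

The argument uses the symmetry under reversal of the velocity, which H\'erau, Hitrik and Sj\"ostrand~\cite{hhs} used to show that the small eigenvalues are real at low temperature. For block operators with such a symmetry, enclosures of the non-real spectrum and variational principles based on Schur complements are known~\cite{tretter,ls}. Schur complements have also been used to bound the inverse of the Langevin generator~\cite{bfls}. Our use of Bochner's identity follows Refs.~[\onlinecite{clw,fll}]. The new ingredient is an inequality in the time domain, Eq.~(\ref{rev}), which turns static estimates into decay bounds without any loss in the rate.

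\section{\textbf{Model}}

We consider a particle with position $x\in\mathbb R^d$ and velocity $v=\dot x$, obeying
\begin{equation}
m\frac{dv}{dt}=-\gamma v-\nabla U(x)+f_s\Big(\hat n-\frac{v}{v_0}\Big)+\xi(t).
\end{equation}
Here $\hat n$ is a fixed unit vector, and $\xi$ is a centred Gaussian noise with $\langle\xi_i(t)\xi_j(t')\rangle=2\gamma k_BT\delta_{ij}\delta(t-t')$. For $d=1$ and $U=kx^2/2$, this is the confined particle of Ref.~[\onlinecite{source}]. We assume $\beta=\gamma+f_s/v_0>0$ and put
\begin{equation}
\Gamma=\frac\beta m,\qquad \theta=\frac{\gamma k_BT}{\beta},\qquad V=\frac{U-f_s\,\hat n\cdot x}{\theta}.
\end{equation}
We divide both $x$ and $v$ by $\sqrt{\theta/m}$ and leave time unchanged. The Hessian of $V$ in the new variables is that of $U$ divided by $m$. Observables evolve with the generator
\begin{equation}
L=\cA-\cS,\qquad \cA=v\cdot\nabla_x-\nabla V\cdot\nabla_v,\qquad \cS=\Gamma(v\cdot\nabla_v-\nabla_v\cdot\nabla_v),
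\end{equation}
and the steady state density is $\pi\propto e^{-V-v^2/2}$. Throughout, $V$ is locally Lipschitz and bounded below, and $e^{-V}$ is integrable.

We work with real observables of zero mean, with scalar product $(f,h)=\int fh\,d\pi$ and norm $\|f\|$. Then $\langle f(0)h(t)\rangle=(f,e^{tL}h)$, so that $\|e^{tL}\|$ is the supremum of all normalized correlations at time $t$. Its decay rate is
\begin{equation}
\Lambda=-\lim_{t\to\infty}t^{-1}\ln\|e^{tL}\|.
\end{equation}
For any Cartesian component $x_1$, we write $X=x_1-\langle x_1\rangle$, $C_x(t)=\langle X(0)X(t)\rangle$ and $C_v(t)=\langle v_1(0)v_1(t)\rangle$. Physical units are restored by multiplying both functions by $\theta/m$. In the harmonic well, with $\kappa=k/m$ and $\omega_1^2=\kappa-\Gamma^2/4$, one has $C_x=c_x/\kappa$ and $C_v=c_v$, where
\begin{equation}\label{harm}
c_x(t)=e^{-\Gamma t/2}\Big(\cos\omega_1t+\frac{\Gamma}{2\omega_1}\sin\omega_1t\Big),\qquad
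c_v(t)=e^{-\Gamma t/2}\Big(\cos\omega_1t-\frac{\Gamma}{2\omega_1}\sin\omega_1t\Big).
\end{equation}

We use two known results.

(i) Under our assumptions, smooth functions of compact support form a core for the generator $L$~\cite{gs}. They also form a core for the self-adjoint operator $H=-\nabla\cdot\nabla+\nabla V\cdot\nabla$ on functions of $x$~\cite{bkr,gs}. After subtracting their means, we call them test functions.

(ii) A probability density $e^{-W}$ on a convex set, with $W-cx^2/2$ convex and $c>0$, satisfies the Poincar\'e inequality $c\,\mathrm{Var}\,\phi\le\langle|\nabla\phi|^2\rangle$. It also satisfies $\langle\phi^2\ln\phi^2\rangle\le(2/c)\langle|\nabla\phi|^2\rangle$ when $\langle\phi^2\rangle=1$. This is the Bakry--\'Emery criterion~\cite{bgl}.

Let $Ru(x,v)=u(x,-v)$, and let $u_\pm=(u\pm Ru)/2$ be the even and odd parts of $u$. The operator $\cA$ is antisymmetric and changes the parity. The operator $\cS$ equals $j\Gamma$ on Hermite polynomials of degree $j$ in $v$. Together with (i), this gives $L^*=RLR$. Hence $(Ru,Lu')$ is symmetric in $u$ and $u'$, and the domain $D(L)$ contains every square integrable $u$ for which the distribution $Lu$ is square integrable.

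For $0\le\lambda\le\Gamma/2$ we put $G=L+\lambda$. For odd $o$ we define $|o|_\lambda^2=(o,(\cS-\lambda)^{-1}o)$. Since $\cS\ge\Gamma\ge2\lambda$ on odd functions, $\lambda|o|_\lambda^2\le\|o\|^2$. The central quantity is the quadratic form
\begin{equation}\label{Phi}
\Phi_\lambda(u)=(u_+,(\cS-\lambda)u_+)+|\cA u_+|_\lambda^2 .
\end{equation}
For a test function $u$, one has $(Gu)_\pm=\cA u_\mp-(\cS-\lambda)u_\pm$. Expanding the squares gives, for any odd $o$,
\begin{equation}\label{id}
(Ru,Gu)-2(o,u_-)=|(Gu)_-+o|_\lambda^2-|\cA u_++o|_\lambda^2-(u_+,(\cS-\lambda)u_+).
\end{equation}
The case $o=0$ reads
\begin{equation}\label{Phi2}
\Phi_\lambda(u)=|(Gu)_-|_\lambda^2-(Ru,Gu).
\end{equation}
This extends $\Phi_\lambda$ continuously to $D(L)$, so lower bounds on $\Phi_\lambda$ need only be checked on test functions.

We treat the problem in three steps. First, we relate the decay of correlations in an arbitrary well to $\Phi_\lambda$. Let $f\in D(L)$, $g=e^{tG}f$ and $w=\int_0^te^{t'G}f\,dt'$, so that $Gw=g-f$. Since $(g,Lg)\le-\Gamma\|g_-\|^2\le-2\lambda\|g_-\|^2$,
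\begin{equation}\label{diss}
\frac{d}{dt}\|g\|^2\le2\lambda(Rg,g)=2\lambda\big(2\|g_+\|^2-\|g\|^2\big).
\end{equation}
By the reversal symmetry, the right side is a total derivative:
\[
\frac d{dt}(R(g+f),w)=(Rg,Gw)+(R(g+f),g)=2(Rg,g).
\]
Integrating, we obtain
\begin{equation}\label{rev}
\|g\|^2-\|f\|^2\le\lambda\,(R(g+f),w).
\end{equation}
This inequality, and the bounds on $g$ derived from it below, extend to all $f$ by density.

Suppose now that $\lambda>0$ and that, for some $0\le\nu\le\lambda$,
\begin{equation}\label{hyp}
\lambda\Phi_\lambda(u)\ge-\nu^2\|u_+\|^2\quad\text{for all }u.
\end{equation}
This says that $\lambda[(u_+,\cS u_+)+|\cA u_+|^2_\lambda]\ge(\lambda^2-\nu^2)\|u_+\|^2$. By the triangle inequality,
\begin{align*}
\lambda\big[(u_+,\cS u_+)+|\cA u_++o|_\lambda^2\big]&\ge\max\big(\sqrt{\lambda^2-\nu^2}\,\|u_+\|-\|o\|,\,0\big)^2\\
&\ge(\lambda^2-\nu^2)\|u_+\|^2-2\lambda\|o\|\,\|u_+\|.
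\end{align*}
Inserting this in Eq.~(\ref{id}) gives
\begin{equation}\label{static}
\lambda\big[(Ru,Gu)-2(o,u_-)\big]\le\|(Gu)_-+o\|^2+2\lambda\|o\|\,\|u_+\|+\nu^2\|u_+\|^2,
\end{equation}
which holds on all of $D(L)$ by (i). In Eq.~(\ref{rev}) we write
\[
(R(g+f),w)=(Rw,Gw)-2(f_-,w_-)+2(f_+,w_+)
\]
and apply Eq.~(\ref{static}) with $u=w$ and $o=f_-$. Since $(Gw)_-+f_-=g_-$, the odd part of $g$ cancels. For $\|f\|=1$ we are left with
\begin{equation}
\|g_+\|^2\le1+2s\lambda\|w_+\|+\nu^2\|w_+\|^2,\qquad s=\|f_+\|+\|f_-\|\le\sqrt2 .
\end{equation}
The function $Y=\int_0^t\|g_+\|\,dt'\ge\|w_+\|$ therefore obeys $\dot Y\le(1+2s\lambda Y+\nu^2Y^2)^{1/2}$, with $Y(0)=0$. The right side increases with $Y$. Comparison with the solution of the corresponding differential equation yields
\begin{equation}\label{even}
\|g_+(t)\|\le B(t)=\cosh\nu t+s\lambda\,\frac{\sinh\nu t}{\nu}.
\end{equation}
For $\nu=0$, Eq.~(\ref{diss}) becomes $(d/dt+2\lambda)\|g\|^2\le4\lambda(1+\sqrt2\lambda t)^2$. This is smaller than $(d/dt+2\lambda)(1+2\lambda t)^2=2\lambda(3+8\lambda t+4\lambda^2t^2)$. Hence
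\begin{equation}\label{decay}
\Phi_\lambda\ge0\quad\Longrightarrow\quad\|e^{tL}\|\le(1+2\lambda t)e^{-\lambda t}.
\end{equation}

Conversely, let $\lambda\le\Gamma/2$ and $\lambda<\Lambda$. Then $\|(L+\mu)^{-1}\|\le N$ for some $N$ and all $0\le\mu\le\lambda$. Suppose that $\Phi_\mu\ge0$, as is the case for $\mu=0$. For an even test function $\psi$, put $u=(L+\mu)^{-1}\psi$. Equation~(\ref{Phi2}) and its bilinear version give
\[
\Phi_\mu(u)=-(u,\psi)\le N\|\psi\|^2,\qquad \Phi_\mu(\psi,u)=-\|\psi\|^2 .
\]
By the Cauchy--Schwarz inequality, $\Phi_\mu(\psi)\ge\|\psi\|^2/N$. Equation~(\ref{Phi}) shows that $\Phi_{\mu+\delta}(\psi)\ge\Phi_\mu(\psi)-\delta\|\psi\|^2$ for $\delta\ge0$. Positivity thus propagates in steps of $1/N$, and $\Phi_\lambda\ge0$. For every well, we conclude that
\begin{equation}\label{var}
\min(\Lambda,\Gamma/2)=\max\{\lambda\in[0,\Gamma/2]:\ \Phi_\lambda\ge0\}.
\end{equation}

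Next, we estimate $\Phi_\lambda$ for wells that satisfy
\begin{equation}\label{class}
V-\tfrac12\kappa x^2\ \text{is convex},\qquad \rho\,\mathrm{Var}\,\phi\le\|\nabla\phi\|^2\ \text{for all }\phi(x).
\end{equation}
Here $\kappa$ may have either sign, $\rho>0$ and $\rho\ge\kappa$. The last condition is no restriction, since for $\kappa>0$ one may always take $\rho=\kappa$ by (ii). On functions of zero mean, $H\ge\rho$.

For a test function $u$, write $u_+=\bar u+u'$. Here $\bar u(x)$ is the average over $v$, and $u'$ contains only Hermite degrees $j\ge2$. Then
\begin{equation}\label{split}
\Phi_\lambda(u)+\lambda\|\bar u\|^2\ge|\cA u_+|_\lambda^2+(2\Gamma-\lambda)\|u'\|^2 .
\end{equation}
For a test function $\phi(x)$, one has $\cA(v\cdot\nabla\phi)=\chi-H\phi$, where $\chi=\sum_{ij}(v_iv_j-\delta_{ij})\partial_i\partial_j\phi$. The antisymmetry of $\cA$ gives
\begin{equation}\label{test}
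(\bar u,H\phi)=(\cA u_+,v\cdot\nabla\phi)+(u',\chi).
\end{equation}
Since $v\cdot\nabla\phi$ has degree one, the first term is at most $\sqrt{\Gamma-\lambda}\,|\cA u_+|_\lambda\|\nabla\phi\|$ in modulus. For the second term, Gaussian averaging and Bochner's identity give
\[
\|\chi\|^2=2\sum_{ij}\|\partial_i\partial_j\phi\|^2=2\|H\phi\|^2-2\langle\nabla\phi\cdot(\mathrm{Hess}\,V)\nabla\phi\rangle\le2(H\phi,(H-\kappa)\phi).
\]
If $V$ is not smooth, the final inequality follows by mollifying $V$. We introduce
\begin{equation}
Z(h)=\Gamma-\lambda+\frac{2(h-\kappa)}{2\Gamma-\lambda},
\end{equation}
which is positive for $h\ge\rho$. Equations~(\ref{split}) and (\ref{test}) and the Cauchy--Schwarz inequality now give
\[
(\bar u,H\phi)^2\le\big[\Phi_\lambda(u)+\lambda\|\bar u\|^2\big]\,(H\phi,Z(H)\phi).
\]
By (i), this holds for all $\phi$ in the domain of $H$. Choosing $\phi=Z(H)^{-1}\bar u$, we obtain
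\begin{equation}\label{lower}
\Phi_\lambda(u)\ge(\bar u,J\bar u),\qquad J=\frac{H-\lambda Z(H)}{Z(H)}.
\end{equation}
The function $h-\lambda Z(h)$ increases with $h$, with slope at least $1/3$. Its minimum over $h\ge\rho$ is
\begin{equation}\label{Delta}
\Delta(\lambda)=\rho-\lambda(\Gamma-\lambda)-\frac{2\lambda(\rho-\kappa)}{2\Gamma-\lambda}.
\end{equation}
On $[0,\Gamma/2]$, $\Delta$ decreases strictly from $\rho$ to $(\rho+2\kappa)/3-\Gamma^2/4$. We set $\lambda_*=\Gamma/2$ if $3\Gamma^2\le4(\rho+2\kappa)$. Otherwise, $\lambda_*$ is the unique root in $(0,\Gamma/2)$ of the cubic equation $(2\Gamma-\lambda)\Delta(\lambda)=0$. In both cases $\Phi_{\lambda_*}\ge0$. By Eq.~(\ref{decay}), every well obeying Eq.~(\ref{class}) satisfies
\begin{equation}\label{main}
|\langle f(0)h(t)\rangle|\le(1+2\lambda_*t)\,e^{-\lambda_*t}\,\|f\|\,\|h\|\qquad\text{for all }f,\ h\text{ and }t\ge0 .
\end{equation}

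More can be said when $0<\kappa\le\Gamma^2/4$. For $\lambda=\Gamma/2$ and $h\ge\kappa$,
\[
\lambda h-\kappa Z(h)=(h-\kappa)\Big(\lambda-\frac{2\kappa}{3\lambda}\Big)\ge0 .
\]
Thus $\lambda J\ge\kappa-\lambda^2$, and Eq.~(\ref{hyp}) holds with $\nu^2=\Gamma^2/4-\kappa=-\omega_1^2$. If $f$ has a definite parity, then $s=1$ and $e^{-\lambda t}B(t)$ is exactly $c_x(t)$. Equation~(\ref{even}) gives
\begin{equation}\label{over}
|\langle f(0)h(t)\rangle|\le c_x(t)\,\|f\|\,\|h\|\qquad\text{for all even }f\text{ and }h .
\end{equation}
Since $B\ge1$ is increasing, Eq.~(\ref{diss}) also gives $\|g\|\le\sqrt2B$. In this regime, therefore, $|C_v(t)|\le\sqrt2\,c_x(t)$ and $\|e^{tL}\|\le2c_x(t)$.

Finally, we derive sharper bounds for $C_v$ and $C_x$, for any well obeying Eq.~(\ref{class}). Let $0<\lambda<\lambda_*$, so that $\Delta>0$ and $G$ is invertible. On $D(L)$ we define the symmetric form
\begin{equation}
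\cF(u,u')=(Gu,Gu')-\lambda(Ru,Gu'),\qquad \cF(u)=\cF(u,u).
\end{equation}
Equation~(\ref{rev}) with $f=Gu$ and $w=e^{tG}u-u$ says that $\cF(e^{tG}u)\le\cF(u)$. Equation~(\ref{Phi2}) and $\Phi_\lambda\ge0$ give $\cF(u)\ge\|(Gu)_+\|^2$. Moreover, $GX=v_1+\lambda X$ implies $\cF(X,u)=(v_1,Gu)$ and $\cF(X)=1$. Hence $(v_1,Gu)^2\le\cF(u)$ by the Cauchy--Schwarz inequality. Combining these facts,
\begin{equation}\label{Fb}
(v_1,e^{tG}Gu)^2\le\cF(u),\qquad (X,e^{tG}Gu)^2\le\|X\|^2\cF(u).
\end{equation}
It remains to estimate $\cF(u)$ when $Gu$ equals $X$ or $v_1$. Let $q=G^{-1}X$. By Eq.~(\ref{Phi2}), $\Phi_\lambda(q)=-(\bar q,X)$. Using Eq.~(\ref{lower}),
\[
\Phi_\lambda(q)=2\Phi_\lambda(q)-\Phi_\lambda(q)\le-2(\bar q,X)-(\bar q,J\bar q)\le(X,J^{-1}X).
\]
Since $\|H^{1/2}X\|=\|\nabla X\|=1$, it follows that
\[
\cF(q)=\|X\|^2+\lambda\Phi_\lambda(q)\le\Big(X,\frac{H}{H-\lambda Z(H)}X\Big)\le\frac1\Delta .
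\]
For the velocity, $G(X-\lambda q)=v_1$ and $\cF(X,q)=(v_1,X)=0$, so that $\cF(X-\lambda q)\le1+\lambda^2/\Delta$. With $\|X\|^2\le1/\rho$, Eq.~(\ref{Fb}) becomes
\begin{equation}\label{env}
|C_v(t)|\le\sqrt{1+\frac{\lambda^2}{\Delta(\lambda)}}\;e^{-\lambda t},\qquad
|C_x(t)|\le\frac{e^{-\lambda t}}{\sqrt{\rho\,\Delta(\lambda)}} .
\end{equation}
By continuity, these bounds also hold at $\lambda=\Gamma/2$ whenever $\Delta(\Gamma/2)>0$.

\section{\textbf{Results and Discussion}}

We begin with wells whose curvature is everywhere at least $k>0$, such as $U=kx^2/2+k_4x^4$ with any $k_4\ge0$. Here we may take $\rho=\kappa=k/m$, and $\Delta(\Gamma/2)=\omega_1^2$. For $\beta^2<4mk$, Eq.~(\ref{env}) reads in physical units
\begin{equation}\label{under}
|C_v(t)|\le\frac{\gamma k_BT}{m\beta}\,\frac{e^{-\beta t/2m}}{\sqrt{1-\beta^2/4mk}},\qquad
|C_x(t)|\le\frac{\gamma k_BT}{k\beta}\,\frac{e^{-\beta t/2m}}{\sqrt{1-\beta^2/4mk}} .
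\end{equation}
These are precisely the envelopes of the harmonic correlation functions, which touch them once in every half period. Neither the rate nor the prefactor can therefore be improved. For $\beta^2\ge4mk$, Eq.~(\ref{over}) gives
\begin{equation}\label{overx}
\frac{|C_x(t)|}{C_x(0)}\le e^{-\beta t/2m}\Big(\cosh\nu t+\frac{\beta}{2m\nu}\sinh\nu t\Big),\qquad \nu=\sqrt{\frac{\beta^2}{4m^2}-\frac km},
\end{equation}
and $C_x(0)\le\gamma k_BT/k\beta$. The harmonic well gives equality at all times. No upper bound on the curvature is needed in either regime.

For these wells, $\lambda_*$ is the harmonic rate $\mathrm{Re}\,[\beta-\sqrt{\beta^2-4mk}]/2m$. With increasing $\gamma$ or $f_s$, it rises until $\gamma+f_s/v_0=2\sqrt{mk}$, where it equals $\sqrt{k/m}$, and then falls. At this critical damping, the harmonic evolution restricted to linear observables has norm $(\lambda_*t+\sqrt{1+\lambda_*^2t^2})e^{-\lambda_*t}$. Thus the term linear in $t$ in Eq.~(\ref{main}) is necessary, and its coefficient $2$ is optimal.

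We next show that $\lambda_*$ is optimal for all $\Gamma$, $\rho$ and $\kappa$, in the sense that
\begin{equation}\label{opt}
\inf\Lambda=\lambda_* ,
\end{equation}
where the infimum runs over all dimensions and all wells obeying Eq.~(\ref{class}). If $\rho=\kappa$, it is attained by the harmonic well of curvature $\kappa$. If $\lambda_*=\Gamma/2$, it is attained by any harmonic well of curvature above $\max(\rho,\Gamma^2/4)$.

In the remaining case, fix any $\lambda\in(\lambda_*,\Gamma/2]$. Since $\Delta(\lambda)<0$, we can choose $\rho'>\rho$ with $\rho'<\lambda Z(\rho')$. By the converse of Eq.~(\ref{decay}) proved above, it is enough to find an admissible well and a function $\psi$ with $\Phi_\lambda(\psi)<0$, because then $\Lambda\le\lambda$. Our wells depend on $z\in\mathbb R^n$ through $r=|z|$, with $n$ large. The reduced potential is $W=V-(n-1)\ln r$, and we put $r_0^2=(n-1)/M$, with $M$ specified below. To check the Poincar\'e inequality, we split a function into its spherical mean and a remainder, as in Ref.~[\onlinecite{bobkov}]. The two parts are orthogonal in both $\langle\phi^2\rangle$ and $\langle|\nabla\phi|^2\rangle$. For the remainder, the angular gradient contributes at least $\langle(n-1)\phi^2/r^2\rangle$.

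For $\kappa\le0$, we take $x=z$, $M=\rho'-\kappa$, $r_1^2=(n-1)/(\rho-\kappa)$ and
\begin{equation}
V=\frac\kappa2r^2+(M-\kappa)r_0\,r+\frac{\rho-\kappa}{2}\max(r-r_1,0)^2 .
\end{equation}
Clearly $V-\kappa x^2/2$ is convex. Also $W''\ge\rho$, so radial functions obey the Poincar\'e inequality by (ii). Since $(M-\kappa)r_0\ge Mr_0\ge(\rho-\kappa)r_1$, we have $V'\ge\rho r$. For $\phi$ of zero spherical mean and $n\ge3$, an integration by parts then gives
\[
\langle|\nabla\phi|^2\rangle\ge\Big\langle(\partial_r\phi)^2+\frac{n-1}{r^2}\phi^2\Big\rangle=\Big\langle\Big(\partial_r\phi-\frac\phi r\Big)^2+\frac{V'}r\phi^2\Big\rangle\ge\rho\langle\phi^2\rangle .
\]
The well is therefore admissible. Moreover, $W'(r_0)=0$, and $W''(r_0+\zeta)\to\rho'$ locally uniformly as $n\to\infty$. By dominated convergence, the variable $\zeta=r-r_0$ tends, with all its moments, to a centred Gaussian of variance $1/\rho'$.

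For $0<\kappa<\rho$, we add one coordinate, writing $x=(y,z)$ and $\zeta=(y,r-r_0)$. We fix $M>\rho'$ and a unit vector $\tau=(\tau_y,\tau_r)$ with positive components and $M\tau_r^2=\rho'-\kappa$. With $\tau^\perp=(-\tau_r,\tau_y)$, $b=(M-\kappa)r_0/\tau_y$ and a large constant $K$, we take
\begin{equation}
V=\frac\kappa2x^2+b\tau_ry+\frac1{2K}\max(b+K\tau^\perp\!\cdot\zeta,0)^2 .
\end{equation}
Again $V-\kappa x^2/2$ is convex. The potential $W$ has curvature at least $\kappa$ in $\zeta$, and its gradient vanishes at $\zeta=0$. On the set $\Omega=\{|\zeta|\le\sqrt{r_0}\}$, as $n\to\infty$, the quantity $(n-1)/r^2$ tends uniformly to $M$, and the Hessian of $W$ tends uniformly to
\[
Q=\kappa I+K\,\tau^\perp\otimes\tau^\perp+M\,e_r\otimes e_r,\qquad e_r=(0,1).
\]
Hence $\zeta$ tends, with all its moments, to a centred Gaussian of covariance $Q^{-1}$. In particular, the probability $\epsilon_n$ of lying outside $\Omega$ tends to zero. As $K\to\infty$, $Q^{-1}\to\tau\otimes\tau/\rho'$. For large $K$ and then large $n$, (ii) and the spherical splitting show that the measure conditioned on $\Omega$ obeys a Poincar\'e inequality with a fixed constant $\rho''>\rho$.

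To pass to the full measure, suppose that for arbitrarily large $n$ some $\phi$ has zero mean, unit norm and $\|\nabla\phi\|^2<\rho$. We use the entropy inequality $\langle\phi^2F\rangle\le\langle\phi^2\ln\phi^2\rangle+\ln\langle e^F\rangle$, with $F=\ln(1/\epsilon_n)$ outside $\Omega$ and $F=0$ inside. By (ii), the weight of $\phi^2$ outside $\Omega$ is then at most $(2\rho/\kappa+\ln2)/\ln(1/\epsilon_n)$, which tends to zero. The conditional variance of $\phi$ therefore tends to one, contradicting $\rho''>\rho$. So this well is also admissible for large $n$.

The same trial function serves in both cases, if we set $\tau=e_r=\tau_r=1$ in the first. With $v_z$ the velocity of $z$ and $\eta$ a real number, let
\begin{equation}
\psi=a\cdot(\zeta-\langle\zeta\rangle)+\frac{\eta\,(|v_z|^2-n)}{2\tau_rMr_0},\qquad a=(1-\eta)\tau+\frac{\eta}{\tau_r}e_r .
\end{equation}
This function is even and lies in $D(L)$, and Eq.~(\ref{Phi2}) reduces to Eq.~(\ref{Phi}) for it. We let $n\to\infty$ and then, in the second case, $K\to\infty$. Since $a\cdot\tau=1$, the squared norm of the first term tends to $1/\rho'$. The second term has Hermite degree two, and its squared norm tends to $\eta^2/[2(\rho'-\kappa)]$. The function
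\[
\cA\psi=\Big(a-\frac{\eta}{\tau_r}\,\frac{\partial_rV}{Mr_0}\,e_r\Big)\cdot\dot\zeta
\]
has degree one. Here $\partial_rV$ equals $Mr_0$ at $\zeta=0$ and is Lipschitz in $\zeta$, uniformly in $n$. Thus $\partial_rV/(Mr_0)\to1$ in mean square, and $\|\cA\psi\|^2\to(1-\eta)^2$. Altogether,
\begin{equation}
\Phi_\lambda(\psi)\to-\frac\lambda{\rho'}+\frac{(2\Gamma-\lambda)\eta^2}{2(\rho'-\kappa)}+\frac{(1-\eta)^2}{\Gamma-\lambda}.
\end{equation}
The minimum over $\eta$ is $1/Z(\rho')-\lambda/\rho'<0$. This proves Eq.~(\ref{opt}).

These wells also explain the last term of Eq.~(\ref{Delta}). The slow coordinate acts as a piston on the remaining degrees of freedom, whose kinetic energy relaxes at the rate $2\Gamma$. The lag in their response is felt as an additional friction.

The best friction can now be found exactly. With $p=2\Gamma-\lambda$,
\[
\rho-\Delta(\lambda)=\lambda\Big[\frac p2+\frac{2(\rho-\kappa)}p\Big]-\frac{\lambda^2}2\ge2\lambda\sqrt{\rho-\kappa}-\frac{\lambda^2}2,
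\]
with equality at $p=2\sqrt{\rho-\kappa}$. Let $\kappa\le0$. Since $\Delta\ge0$ on $[0,\lambda_*]$, the rate $\lambda_*$ cannot exceed the smaller value of $\lambda$ at which the right side equals $\rho$. This gives
\begin{equation}
\max_\Gamma\lambda_*=2\sqrt{\rho-\kappa}-\sqrt{2\rho-4\kappa}.
\end{equation}
The maximum is attained at $\Gamma=\sqrt{\rho-\kappa}+\lambda_*/2$, which does satisfy $\Gamma\ge2\lambda_*$. For convex wells ($\kappa=0$), it is $(2-\sqrt2)\sqrt\rho\approx0.586\sqrt\rho$, at $\Gamma=(2-1/\sqrt2)\sqrt\rho$. The corresponding rate in Ref.~[\onlinecite{fll}] is $\sqrt\rho/[2(2+\sqrt2+\sqrt6)]\approx0.085\sqrt\rho$. At low friction, the rate found there for convex wells behaves as $\Gamma/6$, whereas the optimal value is $\Gamma/2$.

The same rate governs relaxation from a given phase space point $\mathsf z$. If $\nabla V$ is globally Lipschitz, the transition density $P(\mathsf z,\mathsf z')$ at a fixed positive time is bounded~\cite{dm}. By the reversal symmetry, $P(\mathsf z,\mathsf z')/\pi(\mathsf z')=P(R\mathsf z',R\mathsf z)/\pi(\mathsf z)$ is then bounded in $\mathsf z'$. This relative density subsequently evolves with $L^*$. By Eq.~(\ref{main}), the total variation distance to the steady state is at most $C(\mathsf z)(1+2\lambda_*t)e^{-\lambda_*t}$ with a finite $C(\mathsf z)$. For $\kappa>0$ and $\Gamma=2\sqrt\kappa$, the exponent is $\sqrt\kappa$, which is the optimal value for a harmonic well~\cite{bourabee}. For Lipschitz forces, this determines the asymptotic exponent in the problem raised in Ref.~[\onlinecite{bourabee}]. We have not optimized $C(\mathsf z)$.

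Our harmonic prefactors differ from those in Eqs.~(9), (10), (14) and (15) of Ref.~[\onlinecite{source}], where the deterministic forces enter the spectra as if they were white noise. In a harmonic well, the constant force $f_s$ only shifts the mean position by $f_s/k$. A drive $A\sin\omega t$ only adds a periodic mean motion. After averaging over its phase, this contributes the undamped term $A^2\cos\omega t/\{2[(k-m\omega^2)^2+\beta^2\omega^2]\}$ to the position correlation, and $\omega^2$ times that term to the velocity correlation. The fluctuations about the mean obey our Eq.~(\ref{harm}), in agreement with Eq.~(16) of that reference.

\section{Conclusion}

We have extended the harmonic results for a confined Brownian particle with a linear velocity dependent force to anharmonic wells in any dimension. Among all wells of curvature at least $k>0$, the harmonic one relaxes most slowly, for every friction. Its correlation functions supply the optimal bounds in Eqs.~(\ref{under}) and (\ref{overx}). For a general well, the decay rate, up to the value $\beta/2m$, is given exactly by a variational principle. This leads to the explicit rate $\lambda_*$, which is the best that can be guaranteed from the friction, the least curvature and the Poincar\'e constant alone. When $\rho>\kappa$ and $\lambda_*<\Gamma/2$, our extremal wells have large dimension, so a better rate may hold in a fixed dimension. Nonlinear force-velocity relations and periodic driving of an anharmonic well generally break the reversal symmetry used here, and are not covered by our results.

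\end{document}
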